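\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=1.3in,bottom=1.4in,left=1.3in,right=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ord}{\mathrm{ord}}

\title{Hilbert moduli schemes over totally real fields\\ and rational points on Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

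\begin{document}
\maketitle

\begin{abstract}
We bound the Faltings height of abelian varieties of $\GL_2$-type over a totally real field $K$, provided that $K$ has odd degree or that there is a place of potentially multiplicative reduction. The bound is effective, and it is polynomial in the product of the bad primes once two auxiliary good primes are fixed. This gives bounds of the same shape for integral points on coarse Hilbert moduli schemes over $K$. The proof combines a polynomial bound for the heights of Shimura curves, uniform in the base field, with a potential modularity theorem in which the auxiliary field has bounded degree and small discriminant.

As an application we obtain the effective Mordell conjecture for all Fermat curves $a_1x_1^n+a_2x_2^n=a_3x_3^n$ over $\QQ$ whose degree is divisible by $9$ or by twice a prime $p\equiv 3\bmod 4$. This includes almost all even degrees. The height bound is polynomial in the radical of $a_1a_2a_3$, and no assumption is made on Mordell--Weil ranks.
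\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a finite set of rational primes and put $N_S=\prod_{p\in S}p$. Von K\"anel and Kret \cite{KK} bound the height of the $S$-integral points of coarse Hilbert moduli schemes over $\QQ$ by a power of $N_S$. Their proof rests on Serre's modularity conjecture, and they raise the problem of treating other base fields. In this paper we obtain polynomial bounds over totally real fields. Such fields are needed already for classical equations over $\QQ$, and we begin with these.

\subsection{Rational points on Fermat curves}

Let $K$ be a totally real number field and let $a_1,a_2,a_3\in\OO_K$ be nonzero. Consider
\begin{equation}\label{eq:fermat}
a_1x_1^n+a_2x_2^n=a_3x_3^n,\qquad x=(x_1:x_2:x_3)\in\PP^2(K).
\end{equation}
Write $h$ for the absolute logarithmic Weil height, and let $N$ be the product of the rational primes dividing the norm of $a_1a_2a_3$.

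\vspace{0.3cm}
\noindent{\bf Theorem A.}
\emph{Let $n\geq 6$ be divisible by $2$ or by $3$, and suppose that one of the following holds.
\begin{itemize}
\item[(i)] The degree $[K:\QQ]$ is odd, and $n$ is divisible by $9$ or by $2p$ for a prime $p\equiv 3\bmod 4$.
\item[(ii)] Some prime ideal of $\OO_K$ of norm $\equiv-1\bmod n$ divides $a_1a_2a_3$ exactly once.
\end{itemize}
Then every solution of \eqref{eq:fermat} satisfies $h(a_1x_1^n:a_2x_2^n:a_3x_3^n)\leq cN^e$, where $c$ and $e$ are effective constants depending only on $K$ and $n$.}
\vspace{0.3cm}

In particular $nh(x)\leq cN^e+2h(a_1:a_2:a_3)$, so that \eqref{eq:fermat} can in principle be solved. Over $\QQ$, condition (i) covers all coefficients in the degrees $6,9,12,14,18,22,\dotsc$, and the even degrees which it misses have density zero. Corollary~\ref{cor:super} treats superelliptic curves.

\paragraph{Known results.} The finiteness of the set of solutions is due to Faltings \cite{Fa}. The methods of Chabauty and of Demjanenko--Manin require bounds for Mordell--Weil ranks. Alp\"oge \cite{Al} gave an algorithm for the rational points of the curves $x^6+4y^3=a^2$ over totally real fields of odd degree, using a hypergeometric family of abelian varieties. If $6\mid n$, then his method yields a computable bound in case (i), and together with \cite{vK} it yields a polynomial bound when $K=\QQ$. For the other degrees we know of no height bound in the literature which is valid for all coefficients.

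\subsection{Integral points on coarse Hilbert moduli schemes}

We use the terminology of \cite{KK}. Let $Y$ be a variety over $\ZZ$ and let $\nu\geq1$. Suppose that $Y_{\ZZ[1/\nu]}$ is a coarse moduli scheme of an arithmetic moduli problem on the Hilbert moduli stack of a totally real field of degree $g$, and let $Z\subseteq Y$ be a closed subscheme containing the branch locus. A point $P\in Y(\Qb)$ determines an abelian variety $A_P$ over $\Qb$, and $h_\phi(P)$ is the stable Faltings height $h_F(A_P)$.

Our bounds involve two auxiliary primes. For $g,d\geq 1$ and any prime $q$, Lemma~\ref{lem:irr} provides an effective constant $\ell_0(K,g,d,q)$. We call a pair of primes $(q,\ell)$ \emph{admissible} for $(K,g,d)$ if $\ell\geq\ell_0(K,g,d,q)$. Every finite set of primes is disjoint from an admissible pair, and such a pair can be computed.

\vspace{0.3cm}
\noindent{\bf Theorem B.}
\emph{Let $K$ be totally real and let $(q,\ell)$ be admissible for $(K,g,3^{4g})$, with $q\ell$ prime to $3\nu N_S$. Let $P\in(Y\setminus Z)(\OO_K[1/N_S])$. If $[K:\QQ]$ is odd, or if $A_P$ does not have potentially good reduction everywhere, then
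$$h_\phi(P)\leq c(\nu N_S)^e.$$
The constants $c$ and $e$ are effective and depend only on $K$, $g$ and $\ell$.}
\vspace{0.3cm}

By \cite[Thm E]{KK} this applies to the Clebsch--Klein surface $\sigma_2=\sigma_4=0$ minus its five cusps, with $\nu=30$, with $Z$ empty and with the Weil height in place of $h_\phi$.

\subsection{Effective Shafarevich conjecture}

The effective Shafarevich conjecture asks for a computable bound for $h_F(A)$ in terms of the base field, the dimension and the bad places of an abelian variety $A$. Let $A$ be defined over a finite extension $L$ of $K$. As in \cite{KK}, we say that $A$ is \emph{of $\GL_2$-type with $G_K$-isogenies} if $\End^0(A)$ contains a number field $E$ of degree $\dim A$ and if for each $\sigma$ in the absolute Galois group $G_K$ there is an $E$-linear isogeny $\sigma^*A_{\Qb}\to A_{\Qb}$. The second condition is automatic when $L=K$.

\vspace{0.3cm}
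\noindent{\bf Theorem C.}
\emph{Let $K$ be totally real and let $(q,\ell)$ be admissible for $(K,g,d)$, with $q,\ell\notin S$. Let $L/K$ be of degree at most $d$ and unramified outside $S$. Let $A$ be an abelian variety over $L$ of dimension $g$, of $\GL_2$-type with $G_K$-isogenies and with good reduction outside $S$. If $[K:\QQ]$ is odd, or if $A$ does not have potentially good reduction everywhere, then
$$h_F(A)\leq c(D_KN_S)^e.$$
Here $D_K$ is the discriminant of $K$, and $c,e$ are effective and depend only on $[K:\QQ]$, $g$, $d$, $\ell$.}
\vspace{0.3cm}

\paragraph{Known results.} For $L=K=\QQ$ an explicit polynomial bound is due to von K\"anel \cite{vK}; see Murty--Pasten \cite{MP} for elliptic curves and \cite{KK} for $G_\QQ$-isogenies. Pasten \cite{Pa} used Shimura curves to study the height of modular elliptic curves over totally real fields. For $L=K$ of odd degree, Alp\"oge \cite{Al} showed that potential modularity suffices to obtain an algorithm, which however comes without an estimate in terms of $S$.

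\subsubsection{Ideas of the proofs}

We follow the strategy of \cite{vK,Al}. Over an auxiliary totally real field $F$ the variety $A$ becomes modular. Its simple factors then occur in the Jacobian of a Shimura curve over $F$, and isogeny estimates compare the heights. Since $F$ depends on $A$, a polynomial bound requires control of $F$ and a height bound which is uniform in $F$.

\paragraph{Shimura curves.} Over $\QQ$ one can apply Javanpeykar's bounds \cite{Ja}, because modular curves come with Belyi maps of small degree. No such maps are available for Shimura curves over varying fields. In Theorem~\ref{thm:shimura} we instead expand the holomorphic differentials at a single CM point and apply the slope inequality, in the manner of Bost \cite{Bo}. The height of the CM point is given by Yuan--Zhang \cite{YZ}. A theorem of Dwork--Robba \cite{DR} accounts for the level, so that no integral models with bad level structure are needed.

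\paragraph{The auxiliary field.} In Taylor's method \cite{Ta}, the field $F$ is generated by a point on a twisted moduli space, provided by Moret-Bailly's theorem \cite{MB}. For fixed $\ell$ and $g$, these spaces are twists of finitely many varieties, and the twists of each variety all have the same real form. We therefore carry out Moret-Bailly's construction once over $\RR$, and we transport it to each twist by geometry of numbers (Proposition~\ref{prop:potmod}). No conditions at finite places have to be imposed.

\paragraph{Fermat curves.} We attach to a solution of \eqref{eq:fermat} a cyclic cover of the line with four branch points, in the spirit of Darmon \cite{Da} and Alp\"oge \cite{Al}. For most such covers, either the local monodromy is infinite or some eigenspace has the wrong Hodge numbers. There are however two infinite series without these defects. They occur in the description of the Hodge classes on Fermat surfaces, see Aoki--Shioda \cite{AS}. Their Galois representations live over $K(\cos\frac{2\pi}{n})$, which explains the role of totally real fields when $K=\QQ$.

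\subsubsection{Shape and limits of the bounds}

We do not prove the $\GL_2$-case of the effective Shafarevich conjecture over all number fields. Fields with a complex place are not treated. Over totally real fields of even degree we need a finite place at which the automorphic representation is square-integrable, since otherwise it does not occur on a Shimura curve.

The exponent $e$ is computable, but we do not write it down, and it depends on $\ell$. Thus Theorems B and C are effective for every $S$, and they are polynomial as $S$ ranges over the sets which avoid a given admissible pair. Theorem~A has no restriction of this kind. All three results follow from Theorem~\ref{thm:main}, in which the condition on $S$ is replaced by the irreducibility of a residual representation.

\section{Conventions and notation}

The letters $c,e$ denote effective positive constants, which may change from line to line. In each statement we say on what they depend. A quantity is \emph{bounded} if it is at most $c$.

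\paragraph{Fields.} Number fields are subfields of $\Qb\subset\CC$, and $D_K$ is the absolute value of the discriminant of $K$. The words `outside $S$' refer to the finite places not dividing $N_S$. We denote by $\varepsilon$ the $\ell$-adic cyclotomic character.

By Dedekind's discriminant theorem, a field of bounded degree which ramifies only at primes dividing $M$ has discriminant at most $cM^e$. In particular, polynomial bounds for discriminants persist on taking composita and Galois closures of bounded degree. By Minkowski's second theorem, $\OO_K$ contains a $\QQ$-basis of $K$ whose conjugates have absolute value at most $cD_K^{1/2}$, where $c$ depends only on $[K:\QQ]$.

\paragraph{Abelian varieties.} The stable Faltings height is normalized as in \cite{Fa}, and it is additive in products. Let $A,A'$ be isogenous abelian varieties of dimension $g$ over a number field of degree $n$. Bost's lower bound and the isogeny estimate of Gaudron--R\'emond \cite[Thm 1.4]{GR} give
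\begin{gather}
h_F(A)\geq-\tfrac g2\log(2\pi^2),\label{eq:bost}\\
h_F(A')\leq h_F(A)+512g^3\log\bigl((14g)^{64g^2}n\max(h_F(A),\log n,1)^2\bigr).\label{eq:isog}
\end{gather}
All homomorphisms between two abelian varieties are defined over the field of their $3$-torsion points \cite{Si}. An abelian variety is semistable over the field of its $15$-torsion points.

\section{Heights of Shimura curves}

Let $F$ be a totally real field of degree $n\geq2$. Let $B$ be a quaternion algebra over $F$ which is split at the place $F\subset\RR$ and ramified at the other real places. Denote by $\mathfrak d$ the product of its finite ramified primes and by $N_B$ the norm of $\mathfrak d$. Let $\OO_B$ be a maximal order, and let $\Gamma_0\subset\PSL_2(\RR)$ be the image of its group of units of totally positive norm.

Consider a torsion-free subgroup $\Gamma\subseteq\Gamma_0$ of index $m$. The curve $Y=\Gamma\backslash\HH$ covers a Shimura curve and is branched only over algebraic points, so it is defined over $\Qb$. Let $\gamma$ be its genus, let $J$ be its Jacobian and put $\Delta=mD_FN_B$. In this section the constants depend only on $n$.

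\begin{theorem}\label{thm:shimura}
The following statements hold.
\begin{itemize}
\item[(i)] The Jacobian satisfies $h_F(J)\leq c\Delta^e$.
\item[(ii)] Let $A$ be an abelian variety over a number field $L$. If $A_{\Qb}$ is isogenous to an abelian subvariety of $J$, then $h_F(A)\leq c\Delta^e\log(3[L:\QQ])$.
\end{itemize}
\end{theorem}

Shimizu's formula bounds the area of $\Gamma_0\backslash\HH$ by $cD_F^{3/2}N_B$. Hence $\gamma\leq c\Delta^e$, and $\Gamma_0$ is generated by at most $c\Delta^e$ elements.

\subsection{A point of small height}

Let $X$ be the Shimura curve over $F$ of level $\widehat\OO_B^\times$. It is connected. Its geometric components are defined over the narrow Hilbert class field $F^+$, and one of them is $X^0=\Gamma_0\backslash\HH$. For a prime $N\geq3$ not dividing $N_B$, let $X_N\to X$ be the cover of principal level $N$. We use the following results of Yuan--Zhang \cite[$\mathsection$4.1--4.2 and Thm 1.7]{YZ}.

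\begin{itemize}
\item[(a)] The components of $X_N$ are quotients of $\HH$ by groups acting freely. At each finite place $v\nmid N$ the minimal regular model of $X_N$ is semistable, and it is smooth if $v\nmid\mathfrak d$.
\item[(b)] An integral model of $X$ carries a hermitian $\QQ$-line bundle $\bar{\mathcal L}$, the Hodge bundle. Its pullback to each model in (a) is the relative dualizing sheaf. At the infinite places its metric is given by $\|d\tau\|=2\,\mathrm{Im}(\tau)$.
\item[(c)] Let $F'/F$ be a totally imaginary quadratic extension in which the primes dividing $\mathfrak d$ are inert. Let $\eta$ be its character and let $d_{F'/F}$ be the norm of its discriminant. A point $P\in X(\Qb)$ with CM by $\OO_{F'}$ satisfies
$$h_{\bar{\mathcal L}}(P)=-\frac{L'(0,\eta)}{L(0,\eta)}+\frac12\log\frac{N_B}{d_{F'/F}}.$$
Here the height is taken relative to $F$, and $L(s,\eta)$ has no gamma factors.
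\end{itemize}

\begin{lemma}\label{lem:cm}
There is a point $P\in X^0(\Qb)$ as in (c) with $|h_{\bar{\mathcal L}}(P)|\leq c\Delta^e$.
\end{lemma}
\begin{proof}
Choose $a,b\in\OO_F$ such that $T^2+aT+b$ is irreducible modulo each prime dividing $\mathfrak d$. After changing $a,b$ modulo $N_B\OO_F$, their conjugates are at most $cN_BD_F^{1/2}$ in absolute value. On adding to $b$ a multiple of $N_B$ of size at most $c\Delta^e$, we make $a^2-4b$ totally negative. The resulting field $F'$ is as in (c), and $D_{F'}\leq c\Delta^e$.

The class number formula shows that $L(0,\eta)\geq1/c$. The convexity bound and Cauchy's formula give $|L'(0,\eta)|\leq cD_{F'}^e$. This bounds the height in (c). As $X$ is connected, some conjugate of the CM point lies on $X^0$.
\end{proof}

Fix $y\in Y(\Qb)$ above $P$ and let $\Omega$ be the cotangent line of $Y$ at $y$. Since $\Gamma$ is torsion-free, the Hodge bundle pulls back to the canonical bundle of $Y$. Thus $\Omega$ carries a norm at each place of $\Qb$, and its normalized Arakelov degree is $h_{\bar{\mathcal L}}(P)/n$.

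\subsection{Taylor coefficients of differentials}

We equip $H^0(Y,\Omega^1)=H^0(J,\Omega^1)$ with the norms which define $h_F(J)$. At finite places these come from the N\'eron model over a field where $J$ is semistable. At infinite places $\|\omega\|^2=\frac i2\int_Y\omega\wedge\bar\omega$. If $\omega$ vanishes to order at least $j$ at $y$, then its $j$-th Taylor coefficient is a well-defined element $a_j(\omega)\in\Omega^{\otimes(j+1)}$.

\begin{lemma}\label{lem:taylor}
At each place $w$ of $\Qb$ it holds $\|a_j(\omega)\|_w\leq C_w^{j+1}\|\omega\|_w$. Here $C_w=c$ if $w$ is infinite, $C_w=mp$ if $w$ lies over a prime $p\leq m$, and $C_w=1$ otherwise.
\end{lemma}
\begin{proof}
Let $w$ be infinite. Then $Y_w(\CC)=\Gamma'\backslash\HH$, where $\Gamma'$ is torsion-free and comes from the units of a maximal order in a quaternion algebra over $F$ with exactly one split real place. The ratio $\alpha>1$ of the eigenvalues of a nontrivial element of $\Gamma'$ is an algebraic unit of degree at most $2n$, whose conjugates other than $\alpha^{\pm1}$ have absolute value $1$. By Kronecker's theorem $\log\alpha\geq1/c$, and $\log\alpha$ is the translation length.

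Identify $\HH$ with the unit disc so that $u=0$ lies over $y$. Then $\|du\|=1$ at $y$, and a disc $|u|<r$ with $r\geq1/c$ embeds into $Y_w(\CC)$. For $\omega=\sum a_ju^jdu$, integration over this disc gives $\pi|a_j|^2r^{2j+2}\leq(j+1)\|\omega\|^2$. This proves the claim at $w$.

Now let $w$ lie over $p$, and choose $N\neq p$ as above. The groups $\Gamma$ and $\Gamma_N$ which uniformize $Y$ and a component $X_N^0$ of $X_N$ give a curve $Y'=(\Gamma\cap\Gamma_N)\backslash\HH$. It is \'etale over $Y$, and it is \'etale of degree at most $m$ over $X_N^0$. Choose $y'\in Y'(\Qb)$ above $y$ and let $P_N$ be its image in $X_N$.

The point $P_N$ reduces at $w$ to a smooth point of the model in (a). This is clear unless $w$ lies over some $v\mid\mathfrak d$. In that case the level is maximal at $v$ and $F'/F$ is unramified at $v$. By the reciprocity law, $P_N$ is then defined over an extension of $F$ which is unramified at $v$, and sections of a regular model lie in its smooth locus. Hence the residue class of $P_N$ is an open unit disc with a coordinate $z$ centered at $P_N$, and $\|dz\|_w=1$ by (b).

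The theorem of Dwork--Robba \cite[Thm 3.1]{DR} shows that a finite \'etale cover of degree at most $m$ of the open unit disc splits over $|z|<m^{-1}p^{-1/(p-1)}$, and that it splits over the whole disc if $p>m$. We thus obtain an analytic map from $\{|z|<C_w^{-1}\}$ to $Y'$, and then to $Y\subset J$, which sends $0$ to $y$.

Restrict this map to a closed disc $z=\varpi T$, $|T|\leq1$, with $\varpi$ algebraic and $|\varpi|<C_w^{-1}$. We work over a finite extension $k$ of $\QQ_p$ over which everything is defined. Let $H$ be the completion of $k(T)$ for the Gauss norm. The extension $\OO_H/\OO_k$ has ramification index one and separable residue extension. Therefore the resulting point of $J(H)$ extends to an $\OO_H$-point of the N\'eron model \cite[7.2]{BLR}. It follows that $\omega$ pulls back to $f(T)dT$, with $f$ of Gauss norm at most $\|\omega\|_w$. This means $\|a_j(\omega)\|_w|\varpi|^{j+1}\leq\|\omega\|_w$, and we let $|\varpi|$ tend to $C_w^{-1}$.
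\end{proof}

\subsection{Proof of Theorem~\ref{thm:shimura}}

\begin{proof}
Filter $H^0(Y,\Omega^1)$ by the order of vanishing at $y$. There are $\gamma$ nonzero graded pieces. Each has an index $j\leq2\gamma-2$ and is mapped isomorphically to $\Omega^{\otimes(j+1)}$ by $a_j$. The height $h_F(J)$ is the sum of the normalized degrees of these pieces, taken with their subquotient norms. Hence Lemma~\ref{lem:taylor} gives
$$h_F(J)\leq2\gamma^2\Bigl(|h_{\bar{\mathcal L}}(P)|+c+\sum_{p\leq m}\log(mp)\Bigr),$$
and (i) follows from Lemma~\ref{lem:cm}.

To prove (ii) we bound the degree of a field of definition of $J$. The conjugates of $Y\to X^0$ over $F^+$ have the same ramification indices as $Y\to X^0$, so they come from subgroups of $\Gamma_0$ of index $m$. There are at most $(m!)^{c\Delta^e}$ of these, and $[F^+:\QQ]\leq c\Delta^e$. The field of moduli of $Y$ therefore has degree at most $\exp(c\Delta^e)$. The same kind of bound holds for a field $k_0$ over which $J$ is defined with a full level $3$ structure.

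Over $k_0L(A[3])$ the Jacobian is isogenous to a product $A\times A'$. We apply \eqref{eq:isog} to $J$ and $A\times A'$, and we apply \eqref{eq:bost} to $A'$. Since $\dim A\leq\gamma\leq c\Delta^e$, this proves (ii).
\end{proof}

\section{Potential modularity with small discriminant}

Let $F$ be totally real. We say that a continuous representation $\rho:G_F\to\GL_2(\Qb_\ell)$ has \emph{weight two} if it is totally odd, almost everywhere unramified, and de Rham above $\ell$ with all labelled Hodge--Tate weights equal to $\{0,1\}$. Here $\varepsilon$ has weight $1$, and $\varepsilon^{-1}\det\rho$ then has finite order. We call $\rho$ \emph{modular} if it is attached to a cuspidal Hilbert eigenform of parallel weight two. We shall use three known results.

\begin{itemize}
\item[(M1)] Let $\ell=3$ or $\ell\geq7$, and let $\rho$ have weight two. If $\bar\rho$ is irreducible on $G_{F(\zeta_\ell)}$ and is the reduction of a modular representation, then $\rho$ is modular. This rests on the work of Kisin \cite{Ki1} and Gee; see \cite[Thm 3.2.2]{BD} and \cite{Sn}.
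\item[(M2)] For odd $\ell$, an irreducible totally odd $\bar\rho$ with solvable image is the reduction of a modular representation. This is the usual consequence of the Langlands--Tunnell theorem.
\item[(M3)] Let $F'/F$ be a totally real solvable Galois extension. If $\rho|_{G_{F'}}$ is irreducible and modular, then $\rho$ is modular; see \cite[Lem 1.4]{BGHT}.
\end{itemize}

The goal of this section is the following result.

\begin{proposition}\label{prop:potmod}
Let $K$ be totally real, let $\ell\geq7$, and let $\rho$ be a weight two representation of $G_K$ such that $\bar\rho$ is irreducible on $G_{K(\zeta_\ell)}$. Suppose that the projectivization $\bar r$ of $\bar\rho$ takes values in $\PGL_2(\FF_{\ell^f})$, and let $K_{\bar r}$ be the field which it cuts out. Then there is a totally real Galois extension $F/K$ such that $\rho|_{G_F}$ is irreducible and modular and such that
$$[F:K]\leq c,\qquad D_F\leq cD_{K_{\bar r}}^e.$$
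The constants depend only on $[K:\QQ]$, $\ell$ and $f$.
\end{proposition}

\subsection{Totally real points on twists}

Let $G$ be a finite group acting on a smooth projective geometrically connected curve $C$ over $\QQ$, and let $C_0\subseteq C$ be nonempty, open and $G$-stable. For a continuous homomorphism $r:G_K\to G$, the twist $C^r$ over $K$ is defined by the Galois action $x\mapsto r(\sigma)\sigma(x)$. We write $K_r$ for the field cut out by $r$. Likewise an involution $\iota\in G$ defines a real curve $C^\iota$.

\begin{lemma}\label{lem:twist}
Suppose that $C^\iota(\RR)$ is nonempty. Let $K$ be totally real and assume that $r$ sends every complex conjugation to a conjugate of $\iota$. Then $C_0^r$ has a point over a totally real field $F\supseteq K$ with $[F:K]\leq c$ and $D_F\leq cD_{K_r}^e$. The constants depend only on $[K:\QQ]$, on $\iota$ and on the $G$-curve $C_0$.
\end{lemma}
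\begin{proof}
{\bf 1.} We first construct a $G$-linearized ample line bundle on $C$, together with a section over $C^\iota$ whose zeros are simple and lie in $C_0^\iota(\RR)$. Let $\mathcal M$ be any $G$-linearized line bundle on $C$ of degree $\delta>0$, and let $\gamma$ be the genus of $C$. The case $\gamma=0$ is clear, so assume $\gamma\geq1$.

A nonzero differential does not vanish on an arc. Hence there are distinct points $q_1,\dotsc,q_\gamma\in C_0^\iota(\RR)$ at which the map $(x_i)\mapsto\sum(x_i-q_i)$ is a local diffeomorphism to the compact group $\mathrm{Jac}(C^\iota)(\RR)$. Restrict this map to a product $I$ of small disjoint arcs and put $D=\sum q_i$. Its image is a neighbourhood of $0$. By compactness there is $k\geq3$ such that this neighbourhood contains $k$ times the class of $\mathcal M^{\gamma}(-\delta D)$.

Consequently the set of tuples in $I^{k\delta}$ whose sum is the divisor of a section of $\mathcal M^{k\gamma}$ is nonempty. It is a manifold on which any $k\delta-1\geq2$ of the blocks are local coordinates. It therefore contains a tuple of pairwise distinct points. Let $s_0$ be a corresponding real section. Put $V=H^0(C,\mathcal M^{k\gamma})$ and let $V^\iota$ be its twisted real form. Simple real zeros persist under real perturbations. Thus all sections in an open cone $\mathcal C\subset V^\iota$ around $s_0$ have only simple zeros, and these lie in $C_0^\iota(\RR)$.

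{\bf 2.} We next find a small section of the twisted bundle. Fix a $G$-stable lattice in $V$ and a basis $(v_i)$ of it. Let $(\omega_j)$ be a $\QQ$-basis of $K_r$ consisting of integers with conjugates at most $cD_{K_r}^{1/2}$. The twisted space of sections is
$$V^r=\{s\in V\otimes K_r\,;\ r(\sigma)\sigma(s)=s\text{ for all }\sigma\in\mathrm{Gal}(K_r/K)\}.$$
It is spanned over $\QQ$ by the vectors $\sum_\sigma r(\sigma)v_i\otimes\sigma(\omega_j)$. At each real place of $K$, an element of $G$ identifies the completion of $V^r$ with $V^\iota$, and that of $C^r$ with $C^\iota$. The above vectors therefore generate a lattice in $(V^\iota)^{[K:\QQ]}$ of covering radius at most $cD_{K_r}^{1/2}$.

Take a lattice point $s$ nearest to $T(s_0,\dotsc,s_0)$, where $T$ is a sufficiently large constant multiple of $D_{K_r}^{1/2}$. Then $s$ lies in $\mathcal C$ at every real place. Its coordinates in the basis $(v_i)$ are algebraic integers whose conjugates are at most $cD_{K_r}^{1/2}$.

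{\bf 3.} The zero scheme of $s$ is a finite $K$-subscheme of $C_0^r$ of bounded degree, and it splits at every real place. Hence the residue field $F$ of any of its points $x$ is totally real. View $x$ in $C(\Qb)$. For a fixed finite morphism $\varphi:C\to\PP^1$ over $\QQ$, the norm of $s$ along $\varphi$ is a nonzero binary form. Its coefficients are fixed polynomials in the coordinates of $s$, and it vanishes at $\varphi(x)$. Thus $h(\varphi(x))\leq c\log(2D_{K_r})$.

We apply this to the coordinate functions of an embedding of $C$. It follows that $\QQ(x)$ has bounded degree and is generated by numbers of height at most $c\log(2D_{K_r})$. Its discriminant is then at most $cD_{K_r}^e$. Since $F\subseteq K_r\cdot\QQ(x)$, the lemma follows.
\end{proof}

The integer $k$, the section $s_0$ and the cone $\mathcal C$ do not depend on $K$ or $r$. They are characterized by semialgebraic conditions and can be found by a finite search, so the constants are effective.

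\subsection{Proof of Proposition~\ref{prop:potmod}}

\begin{proof}
If $\bar r$ has solvable image, then (M2) and (M1) allow us to take $F=K$. We now assume that the image is not solvable. Put $k=\FF_{\ell^{2f}}$ and $G=\PSL_2(k)$, so that $\bar r$ takes values in $G$.

{\bf 1.} We construct a $G$-curve depending only on $\ell$ and $f$. Choose a totally real field $M$ of degree $2f$ in which $\ell$ is inert and $3$ splits completely, and choose a prime $\mathfrak t\mid3$ of $M$. Let $E_0$ be an elliptic curve over $\QQ$ whose mod $3$ representation is surjective. Consider the moduli space over $\QQ$ of polarized abelian varieties $A'$ with real multiplication by $\OO_M$ and with an isomorphism $A'[\mathfrak t]\cong E_0[3]$. It is a smooth fine moduli space.

Let $W$ be its component through the rational point $E_0\otimes\OO_M$. Then $W(\CC)$ is the quotient of $\HH^{2f}$ by the principal congruence subgroup of level $\mathfrak t$ in $\SL_2(\OO_M)$. By strong approximation, the $\ell$-torsion of the universal abelian scheme has geometric monodromy $\SL_2(k)$. Its determinant takes values in $\FF_\ell^\times$, which consists of squares in $k$. Its projectivization therefore defines a geometrically connected $G$-torsor over $W$.

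By Bertini's theorem there is a smooth curve $U\subset W$ over $\QQ$ with a real point, over which this torsor $C_0\to U$ remains geometrically connected. Let $C$ be the smooth compactification of $C_0$. At a real point of $U$, complex conjugation acts through an involution $\iota\in G$. Hence $C^\iota(\RR)$ is nonempty.

{\bf 2.} All involutions of $G$ are conjugate, and $\bar\rho$ is totally odd. Thus Lemma~\ref{lem:twist} applies to $\bar r$. Let $F$ be the Galois closure over $\QQ$ of the field which it provides. Then $F$ is totally real and satisfies the required bounds. The point of $C_0^{\bar r}(F)$ gives an abelian variety $A'$ over $F$ and a character $\bar\chi$ of $G_F$ with
$$A'[\mathfrak t]\cong E_0[3]\quad\text{and}\quad\bar\rho|_{G_F}\cong A'[\ell]\otimes_k\bar\chi.$$

{\bf 3.} The image of $G_F$ in $\mathrm{Aut}(E_0[3])=\GL_2(\FF_3)$ is normal and contains an element of determinant $-1$. It is therefore the whole group. By (M2) and (M1), the $\mathfrak t$-adic representation of $A'$ is modular, and hence so is the compatible system of $A'$. After twisting by a lift of $\bar\chi$, we see that $\bar\rho|_{G_F}$ is the reduction of a modular representation.

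By Dickson's classification, $\bar r(G_K)$ has a nonabelian simple subgroup which lies in every nontrivial normal subgroup. The normal subgroup $\bar r(G_F)$ is nontrivial because it contains the complex conjugations. So it contains this simple group, and so does $\bar r(G_{F(\zeta_\ell)})$. Thus $\bar\rho$ is irreducible on $G_{F(\zeta_\ell)}$, and (M1) completes the proof.
\end{proof}

\section{Effective Shafarevich conjecture}

Let $K$ be a totally real field. To treat $G_K$-isogenies and Fermat curves together, we work with projective representations. A \emph{datum} over $K$ of type $(g,d,S)$ at the prime $\ell$ consists of the following.
\begin{itemize}
\item An extension $L/K$ of degree at most $d$ which is unramified outside $S$, and an abelian variety $A$ over $L$ of dimension $g$ with good reduction outside $S$.
\item A field $E\subseteq\End^0(A)$ of degree $g$ such that $\mathrm{Lie}(A)$ is free over $E\otimes L$, and a prime $\lambda\mid\ell$ of $E$. We write $V_\lambda$ for the $\lambda$-adic Tate module, of dimension two over $E_\lambda$.
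\item A continuous homomorphism $r:G_K\to\PGL(V_\lambda)$ which extends the projective action of $G_L$ and which is nontrivial on every complex conjugation.
\end{itemize}
We allow $\ell\in S$. The homomorphism $r$ is unramified outside $S\cup\{\ell\}$. Over a ramified quadratic extension of $E_\lambda$ its image fixes a vertex of the Bruhat--Tits tree. This gives a reduction $\bar r:G_K\to\PGL_2(\FF_{\ell^f})$ with $f\leq g$. We say that $\bar r$ is irreducible on a subgroup if that subgroup has no fixed point in $\PP^1(\bar\FF_\ell)$. Finally, we call a finite place $v\nmid\ell$ of $K$ \emph{discrete} if its decomposition group has nonabelian image under $r$.

\begin{theorem}\label{thm:main}
Consider a datum over $K$ of type $(g,d,S)$ at a prime $\ell\geq7$, and suppose that $\bar r$ is irreducible on $G_{K(\zeta_\ell)}$. If $[K:\QQ]$ is odd or if there is a discrete place, then
$$h_F(A)\leq c(D_KN_S)^e,$$
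where $c$ and $e$ depend only on $[K:\QQ]$, $g$, $d$ and $\ell$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

We shall not control the conductor of a lift of $r$. The geometric components of a Shimura curve only see the conductor up to twists, and for this we have the following local lemma.

\begin{lemma}\label{lem:cond}
Let $W$ be a two-dimensional Frobenius-semisimple Weil--Deligne representation of a $p$-adic field $k$ of degree at most $n$. Suppose that inertia has projective image of order at most $b$. Then some twist of $W$ has conductor exponent bounded in terms of $n$ and $b$.
\end{lemma}
\begin{proof}
The ramification breaks of $\mathrm{Ad}\,W$ are bounded, and the ramification is tame if $p>b$. If $W$ is special, then it has a twist of conductor exponent one. If it is a sum of two characters, then it has a twist $1\oplus\chi$ with $\chi\subset\mathrm{Ad}\,W$.

Suppose that $W$ is induced from a character $\theta$ of a quadratic extension $k'$ with involution $\sigma$. Then $\chi=\theta/\theta^\sigma$ has bounded conductor. An element $u\in k'$ of norm one near $1$ equals $x/\sigma(x)$ for $x=(1+u)/2$, so that $\theta(u)=\chi(x)$. Hence $\theta$ agrees on the elements of norm one with a character $\theta'$ of bounded conductor. As $\theta'/\theta$ factors through the norm, $\theta'$ induces a twist of $W$.

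In the remaining case $p=2$ and the projective image is $A_4$ or $S_4$. There are finitely many such projective representations for the fields $k$ in question, and we choose a lift of each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $R=2D_KN_S$.

{\bf 1.} We lift $r$. The obstruction to a lift with determinant $\varepsilon$ lies in $H^2(G_K,\{\pm1\})$. By Tate's theorem \cite[$\mathsection$6]{Se} it vanishes in $H^2(G_K,\QQ/\ZZ)$. Hence $r$ lifts to $\rho:G_K\to\GL_2(\Qb_\ell)$ with $\varepsilon^{-1}\det\rho$ of finite order.

The condition on $\mathrm{Lie}(A)$ shows that $V_\lambda$ has all labelled Hodge--Tate weights equal to $\{0,1\}$, so that $\varepsilon^{-1}\det V_\lambda$ has finite order as well. Thus $\rho|_{G_L}$ is the twist of $V_\lambda$ by a character of finite order. A complex conjugation is sent to a nonscalar involution, and we conclude that $\rho$ has weight two.

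{\bf 2.} The field $K_{\bar r}$ has bounded degree and discriminant at most $cR^e$. Proposition~\ref{prop:potmod} gives a Galois extension $F_1/K$ over which $\rho$ is modular. If $[K:\QQ]$ is odd, then let $F\subseteq F_1$ be the fixed field of a Sylow $2$-subgroup of $\mathrm{Gal}(F_1/K)$, as in \cite{Sn}. Otherwise let $F$ be the fixed field of a decomposition group at a discrete place $v$. In the latter case $F$ has a place $v_0$ with $F_{v_0}=K_v$.

In both cases $F_1/F$ is solvable. By (M3), the representation $\rho|_{G_F}$ comes from a cuspidal automorphic representation $\pi$ of parallel weight two. If $F=\QQ$, then we make a base change to the cubic subfield of $\QQ(\zeta_7)$. Now $n=[F:\QQ]$ satisfies $2\leq n\leq c$, and $D_F\leq cR^e$.

{\bf 3.} We transfer $\pi$ to a Shimura curve. Local-global compatibility holds for $\pi$ at all finite places \cite{Ca,Ki2}. If $n$ is odd, then let $B$ be the quaternion algebra ramified exactly at the real places other than $F\subset\RR$. If $n$ is even, then let $B$ ramify in addition at $v_0$.

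A local representation whose Frobenius-semisimple Weil--Deligne representation is a sum of two characters has abelian projective image. Hence $\pi_{v_0}$ is essentially square-integrable. Moreover $v_0\mid N_S$, because $r$ is ramified at $v$. In both cases $N_B\leq R^e$, and $\pi$ has a Jacquet--Langlands transfer $\pi^B$.

{\bf 4.} We next bound the level. At places not dividing $\ell N_S$, the local component of $\pi$ is a twist of an unramified representation. Since $A$ is semistable over an extension of $K$ of bounded degree, Lemma~\ref{lem:cond} applies at the other places. Twisting does not affect the action of elements of reduced norm one. Hence for some $M=(3\ell N_S)^e$ there is a nonzero vector of $\pi^B$ fixed by
$$U^1=\{u\in\widehat\OO_B^\times\,;\ \mathrm{nrd}(u)=1,\ u\equiv1\bmod M\}.$$
This vector is fixed by an open subgroup $U\subseteq\widehat\OO_B^\times$ containing $U^1$.

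Let $X_U$ be the Shimura curve of level $U$. Each of its geometric components is covered by $\Gamma\backslash\HH$, where $\Gamma$ is the principal congruence subgroup of level $M$ in the norm one units of a maximal order of $B$. This group is torsion-free, and its index in the corresponding group $\Gamma_0$ is at most $2^nM^{4n}\leq cR^e$.

{\bf 5.} By \cite{Ca}, a twist of $\rho|_{G_F}$ by a character of finite order occurs in the Tate module of $\mathrm{Jac}(X_U)$. So $V_\lambda\otimes\Qb_\ell$ occurs there as a representation of an open subgroup of $G_F$. Each isotypic component of $A_{\Qb}$ is stable under $E$ and thus contributes to $V_\lambda$. By Faltings' isogeny theorem \cite{Fa}, every simple factor $A_i$ of $A_{\Qb}$ is then a factor of the Jacobian of one of the curves $\Gamma\backslash\HH$ of step 4.

Over $L(A[3])$, which has bounded degree, $A$ is isogenous to a product of the $A_i$. Theorem~\ref{thm:shimura}~(ii) gives $h_F(A_i)\leq cR^e$, and \eqref{eq:isog} completes the proof.
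\end{proof}

\subsection{Residual irreducibility}

The next lemma verifies the hypothesis on $\bar r$ at a prime which does not depend on $S$. Its proof adapts the classical study of isogeny characters; see Momose \cite{Mo}, Freitas--Siksek \cite{FS} and \cite{Al}.

\begin{lemma}\label{lem:irr}
For each prime $q$ there is an effective constant $\ell_0=\ell_0(K,g,d,q)\geq7$ with the following property. Consider a datum over $K$ of type $(g,d,S)$ at a prime $\ell\geq\ell_0$, and suppose:
\begin{itemize}
\item[(1)] $A$ has potentially good reduction at some place above $q$.
\item[(2)] For each place $w\mid\ell$ of $L$, either $A$ has good reduction at $w$ and $L/K$ is unramified at $w$, or $A$ has potentially good ordinary reduction at $w$.
\end{itemize}
Then $\bar r$ is irreducible on $G_{K(\zeta_\ell)}$.
\end{lemma}
\begin{proof}
Let $L'$ be the Galois closure of $L(A[15])$ over $K$. Its degree over $K$ divides an even number $M$ depending only on $g$ and $d$. We assume that $\ell>2M+1$ and that $\ell\nmid qD_K$.

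{\bf 1.} Let $v\mid\ell$ be a place of $K$. On the inertia group $I_v$, a lift of $\bar r$ has semisimplification $\psi_1\oplus\psi_2$. Put $\theta_v=\psi_1/\psi_2$. We claim that
\begin{equation}\label{eq:inertia}
\theta_v^M=\prod_j\omega_j^{Ms_j},\qquad s_j\in\{1,-1\},
\end{equation}
where the $\omega_j$ are the fundamental characters of a sufficiently divisible level.

In the first case of (2) we take the $\psi_i$ from the reduction of $V_\lambda$. By Raynaud \cite[3.4.4]{Ra}, each $\psi_i$ is a product of the $\omega_j$ with exponents $0$ or $1$. The character $\varepsilon^{-1}\det V_\lambda$ is crystalline of finite order, hence unramified. So $\psi_1\psi_2=\prod\omega_j$, and the exponents of $\psi_1$ and $\psi_2$ are complementary. In the second case of (2), the inertia group of $L'$ acts on $V_\lambda$ through the characters $\varepsilon$ and $1$. Thus $\theta_v^M=\bar\varepsilon^{\pm M}$. This proves the claim. As $\ell>2M+1$, it follows from \eqref{eq:inertia} that $\theta_v^2\neq1$, and that $\theta_v$ determines the signs $s_j$.

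{\bf 2.} Suppose that $\bar r$ is reducible on $G_{K(\zeta_\ell)}$ but not on $G_K$. Then it is dihedral with respect to the quadratic subextension of $K(\zeta_\ell)/K$, which is ramified at $v$. The group $\bar r(I_v)$ has order prime to $\ell$, so it is cyclic. It contains a reflection and thus has order two. This contradicts $\theta_v^2\neq1$.

{\bf 3.} Suppose that $\bar r$ is reducible on $G_K$, and let $\theta$ be the ratio of its two diagonal characters. Then $\theta^M$ is unramified at all places not dividing $\ell$, since $A$ is semistable over $L'$. Because $\theta$ is a character of $G_K$, the uniqueness of the signs shows that \eqref{eq:inertia} holds with the fundamental characters of the residue field of $v$.

Fix a prime $\mathfrak l\mid\ell$ of $\Qb$. It identifies these characters, for all $v\mid\ell$ together, with the embeddings $\tau:K\to\Qb$. Class field theory gives
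$$\prod_\tau\tau(u)^{Ms_\tau}\equiv1\bmod\mathfrak l,\qquad u\in\OO_K^\times.$$
If the signs $s_\tau$ are not all equal, then by Dirichlet's theorem the product differs from $1$ for some member of a fixed system of fundamental units. This bounds $\ell$ effectively.

We may thus assume that all signs are $1$, after inverting $\theta$ if necessary. Then $(\theta/\bar\varepsilon)^M$ is everywhere unramified, and $\theta^b=\bar\varepsilon^{\,b}$ for $b=M\,|\mathrm{Pic}(\OO_K)|$. By (1) there is a place of $L'$ above $q$ at which $A$ has good reduction. Let $Q$ be its norm and let $\alpha,\beta$ be the eigenvalues of its Frobenius on $V_\lambda$, suitably ordered. The algebraic integer $\alpha^b-Q^b\beta^b$ is divisible by a prime above $\ell$. It is nonzero since $|\alpha|=|\beta|=Q^{1/2}$, and its norm is bounded in terms of $K,g,d,q$. This again bounds $\ell$.
\end{proof}

\subsection{Proof of Theorems B and C}

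\begin{proof}[Proof of Theorem C]
If $A_{\Qb}$ has CM, then \cite[Thm 7.1 (ii)]{KK} gives $h_F(A)\leq(3g)^{(5g)^2}\mathrm{rad}(N_SD_L)^{5g}$, which suffices. We assume that $A_{\Qb}$ has no CM. Then $E$ is its own commutant in $\End^0(A_{\Qb})$. The isogenies $\mu_\sigma:\sigma^*A_{\Qb}\to A_{\Qb}$ are therefore unique up to $E^\times$. For any $\lambda\mid\ell$, the maps $\mu_\sigma\circ\sigma$ define a homomorphism $r:G_K\to\PGL(V_\lambda)$ extending the action of $G_L$.

Let $\sigma$ be the complex conjugation of some embedding $\Qb\to\CC$. Then $\mu_\sigma\circ\sigma$ is an $E$-linear automorphism of $H_1(A(\CC),\QQ)$ which interchanges the two Hodge types. It is thus not a scalar, and both Hodge types have dimension one at each embedding of $E$. Hence we have a datum of type $(g,d,S)$.

As $q,\ell\notin S$, Lemma~\ref{lem:irr} applies. Suppose that $A$ does not have potentially good reduction at some place. The character group of the toric part is, after tensoring with $\QQ$, a nonzero $E$-vector space. So the monodromy operator is nonzero on $V_\lambda$, and the place of $K$ below is discrete. Now Theorem~\ref{thm:main} gives the result.
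\end{proof}

\begin{proof}[Proof of Theorem B]
Let $S'$ be the set of primes dividing $3\nu N_S$. Pull back along $P$ the cover of $Y$ obtained by adding a principal level $3$ structure. By \cite[Lem 5.2]{KK}, a connected component of the pullback is finite \'etale over $\OO_K[1/N_{S'}]$, and its function field $L$ satisfies $[L:K]\leq3^{4g}$. It carries an abelian scheme with real multiplication, whose generic fiber $A$ is a model of $A_P$.

Since $P$ is fixed by $G_K$ and $Y$ is a coarse moduli scheme, $A_{\Qb}$ is isomorphic to its $G_K$-conjugates compatibly with the real multiplication. Theorem~C, applied with $S'$, now bounds $h_\phi(P)=h_F(A)$.
\end{proof}

\section{Rational points on Fermat curves}

Let $K$ be totally real and let $m\geq6$ be divisible by $2$ or by $3$. Fix a primitive $m$-th root of unity $\zeta$ and put $K'=K(\zeta+\zeta^{-1})$. For $t\in K\setminus\{0,1\}$ and a finite place $v$ of $K$, define
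$$\mu_v(t)=\max\bigl(\ord_v(t),\ \ord_v(1-t),\ -\ord_v(t)\bigr).$$
This is the multiplicity with which $t$ meets $\{0,1,\infty\}$ at $v$. We shall deduce Theorem~A from the following exponential $abc$ inequality, in which $m$-th powers are disregarded.

\begin{proposition}\label{prop:abc}
Suppose that $m\mid\mu_v(t)$ for all $v$ outside $S$. Assume that $[K':\QQ]$ is odd, or that $\mu_v(t)$ is prime to $m$ for some $v$ of norm $\equiv-1\bmod m$. Then $h(t)\leq cN_S^e$, where $c$ and $e$ depend only on $K$ and $m$.
\end{proposition}

\subsection{Two series of hypergeometric families}

Define
$$(b_1,b_2,b_3,b_4)=\begin{cases}(1,\ 1+\frac m2,\ m-2,\ \frac m2)&\text{if $m$ is even},\\[2pt] (1,\ 1+\frac m3,\ 1+\frac{2m}3,\ m-3)&\text{if $m$ is odd}.\end{cases}$$
These integers have sum $2m$, and none of them is divisible by $m$. Let $C_t$ be the smooth projective curve with affine equation
$$y^m=x^{b_1}(x-1)^{b_2}(x-t)^{b_3}.$$
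Let $A_t$ be the largest abelian subvariety of $\mathrm{Jac}(C_t)$ on which $y\mapsto\zeta y$ satisfies the $m$-th cyclotomic polynomial. It is defined over $K$, and $E=\QQ(\zeta)$ acts on it over $L=K(\zeta)$. For each faithful character of the covering group, the eigenspace in $H^1(C_t)$ has dimension two. Hence $\dim A_t=[E:\QQ]$. We refer to \cite{DM} for the basic properties of these eigenspaces.

\begin{lemma}\label{lem:family}
The following statements hold.
\begin{itemize}
\item[(i)] The module $\mathrm{Lie}(A_{t,L})$ is free over $E\otimes L$.
\item[(ii)] The local monodromies of the family at $0,1,\infty$ have order dividing $m$. On each eigenspace their projective order is at least $3$.
\item[(iii)] It holds $h(t)\leq c\max(1,h_F(A_t))$, with $c$ depending only on $m$.
\end{itemize}
\end{lemma}
\begin{proof}
By the Chevalley--Weil formula, (i) amounts to $\sum_i\{kb_i/m\}=2$ for all $k$ prime to $m$. Here $\{\cdot\}$ is the fractional part. With $z=k/m$, this follows from the identities
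$$\{z\}+\{z+\tfrac12\}=\{2z\}+\tfrac12,\qquad\{z\}+\{z+\tfrac13\}+\{z+\tfrac23\}=\{3z\}+1.$$

The periods of an eigenspace satisfy a hypergeometric equation. Up to a factor $k$ prime to $m$, and modulo $\ZZ$, its exponents at $0$, $1$ and $\infty$ are
$$\bigl(0,\tfrac{b_1+b_3}m\bigr),\qquad\bigl(0,\tfrac{b_2+b_3}m\bigr),\qquad\bigl(-\tfrac{b_3}m,-\tfrac{b_1+b_2+b_3}m\bigr).$$
For (ii) it thus suffices to show that $b_1+b_3$, $b_2+b_3$ and $b_1+b_2$ have order at least $3$ in $\ZZ/m\ZZ$. For even $m$ these classes are $-1$, $\frac m2-1$ and $\frac m2+2$. Their greatest common divisors with $m$ divide $4$, and the value $4$ occurs only if $m\equiv4\bmod8$, in which case $m\geq12$. For odd $m$ the classes are $2+\frac{2m}3$, $2$ and $2+\frac m3$. Their greatest common divisors with $m\geq9$ divide $3$. This proves (ii).

The monodromy on an eigenspace is irreducible since no $b_i$ is divisible by $m$. By (i) it preserves an indefinite hermitian form. It is therefore infinite, and the family is not isotrivial. After a fixed finite base change and a fixed isogeny, the family is principally polarized and has a theta structure. Its theta constants then define a nonconstant map from a fixed curve to projective space. So the theta height is at least $h(t)/c-c$, and Pazuki's comparison \cite[Cor 1.3]{Pz} with the Faltings height gives (iii).
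\end{proof}

\paragraph{Reduction.} The family $A_t$ is an abelian scheme over $\PP^1\setminus\{0,1,\infty\}$ away from $m$. Let $v\nmid m$ be a finite place of $K$. By Abhyankar's lemma, inertia at $v$ acts on the Tate modules prime to $v$ through its tame quotient, and a generator acts as a conjugate of the $\mu_v(t)$-th power of a local monodromy. By Lemma~\ref{lem:family}~(ii), $A_t$ thus has potentially good reduction at $v$. The reduction is good if $m\mid\mu_v(t)$.

\begin{lemma}\label{lem:ordinary}
If $v$ lies over a prime $\ell\equiv1\bmod m$ and $\mu_v(t)>0$, then $A_t$ has potentially good ordinary reduction at $v$.
\end{lemma}
\begin{proof}
The stable reduction of $(\PP^1;0,1,t,\infty)$ consists of two lines, each with three special points. Since $\ell\nmid m$, after a finite extension $C_t$ has a semistable model whose special fiber is an admissible cyclic cover of this curve. Each component is a cyclic cover of a line, of degree dividing $m$ and branched at no more than three points. It is therefore a quotient of the Fermat curve of degree $m$, which is ordinary for $\ell\equiv1\bmod m$ by Stickelberger's theorem. The reduction of $A_t$ is an isogeny factor of the product of the Jacobians of these components.
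\end{proof}

\paragraph{Descent to $K'$.} The variety $A_t$ is of $\GL_2$-type only over the CM field $L$. However, its projective representations extend to the totally real subfield $K'$.

\begin{lemma}\label{lem:descent}
For each prime $\lambda$ of $E$, the projective action of $G_L$ on $V_\lambda(A_t)$ extends to a continuous homomorphism $r:G_{K'}\to\PGL(V_\lambda)$ which is nontrivial on all complex conjugations.
\end{lemma}
\begin{proof}
Put $E_0=\QQ(\zeta+\zeta^{-1})$ and $H=H_1(A_t(\CC),\QQ)$. Let $\mathfrak g$ be the Lie algebra of $E$-linear endomorphisms of $H$ which have $E$-trace zero and are skew for the polarization. The Rosati involution is complex conjugation on $E$, so $\mathfrak g$ is an $E_0$-form of $\mathfrak{sl}_E(H)$.

The group $G_{K'}$ acts on $H\otimes\QQ_\ell$. It normalizes $E$, centralizes $E_0$ and preserves the polarization up to scalars. It thus acts $E_0$-linearly on $\mathfrak g\otimes\QQ_\ell$, and then on $\mathfrak g\otimes_{E_0}E_\lambda=\mathfrak{sl}(V_\lambda)$. The automorphism group of this Lie algebra is $\PGL(V_\lambda)$, and we obtain $r$.

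A complex conjugation acts through an $E_0$-linear automorphism of $\mathfrak g$, formed with respect to the corresponding complex embedding. By Lemma~\ref{lem:family}~(i), the complex structure of $H\otimes\RR$ lies in $\mathfrak g\otimes\RR$, and it is sent to its negative. So this automorphism is nontrivial, and it remains nontrivial over $E_\lambda$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:abc} and Theorem A}

\begin{proof}[Proof of Proposition~\ref{prop:abc}]
Enlarge $S$ by the primes dividing $m$ and put $g=[E:\QQ]$. Let $q$ be the least prime not dividing $m$. Let $\ell$ be the least prime with $\ell\equiv1\bmod m$ and $\ell\geq\ell_0(K',g,2,q)$. These primes depend only on $K$ and $m$, and they may lie in $S$.

By Lemmas~\ref{lem:family} and \ref{lem:descent}, the variety $A_t$ and a prime $\lambda\mid\ell$ give a datum over $K'$ of type $(g,2,S)$. Condition (1) of Lemma~\ref{lem:irr} holds since $q\nmid m$. Condition (2) holds by good reduction if $\mu_v(t)=0$, and by Lemma~\ref{lem:ordinary} otherwise. Hence $\bar r$ is irreducible on $G_{K'(\zeta_\ell)}$.

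Suppose that $v$ has norm $\equiv-1\bmod m$ and that $\mu_v(t)$ is prime to $m$. Then $v\nmid\ell$, and $v$ splits completely in $K'$. At a place of $K'$ above $v$, the image of inertia under $r$ is cyclic, of order dividing $m$ and at least $3$. Frobenius acts on tame inertia by raising to the norm of $v$, so it inverts this image. The place is therefore discrete.

In both cases of the proposition, Theorem~\ref{thm:main} now gives $h_F(A_t)\leq cN_S^e$. We conclude by Lemma~\ref{lem:family}~(iii).
\end{proof}

\begin{proof}[Proof of Theorem A]
If $x_1x_2x_3=0$, then the height in question is zero. Otherwise put $t=a_1x_1^n/(a_3x_3^n)$, so that $1-t=a_2x_2^n/(a_3x_3^n)$. Then $n\mid\mu_v(t)$ for all $v\nmid N$, and the height to be bounded is at most $h(t)+\log2$.

In case (i) take $m=9$ or $m=2p$ dividing $n$. The field $\QQ(\zeta+\zeta^{-1})$ is Galois of odd degree $3$ or $(p-1)/2$. Thus $[K':\QQ]$ is odd and Proposition~\ref{prop:abc} applies.

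In case (ii) take $m=n$ and let $v$ be the given prime. The valuations of the three terms of \eqref{eq:fermat} are congruent to $0,0,1$ modulo $n$ in some order, and the smallest of them occurs at least twice. Hence $\mu_v(t)\equiv1\bmod n$, and Proposition~\ref{prop:abc} applies again.
\end{proof}

The same argument treats curves which vary in moduli.

\begin{corollary}\label{cor:super}
Let $K$ and $n$ satisfy (i) of Theorem A. Let $f\in\OO_K[x]$ be separable with at least three roots $\alpha_1,\alpha_2,\alpha_3$ in $K$. Suppose that the leading coefficient and the discriminant of $f$ are units outside $S$. Then every solution $(x,y)\in K^2$ of $y^n=f(x)$ satisfies
$$h(x)\leq cN_S^e+c\max_ih(\alpha_i),$$
where $c$ and $e$ are effective and depend only on $K$ and $n$.
\end{corollary}
\begin{proof}
We may assume that $x$ is not one of the $\alpha_i$. Let $t$ be the image of $x$ under the M\"obius transformation which sends $\alpha_1,\alpha_2,\alpha_3$ to $0,1,\infty$. Let $v$ be a place outside $S$. The roots of $f$ are integral at $v$ and distinct modulo $v$. If $\mu_v(t)>0$, then $x$ is congruent to one of the $\alpha_i$, and $\mu_v(t)=\ord_v(x-\alpha_i)=\ord_vf(x)$ is divisible by $n$. Proposition~\ref{prop:abc} bounds $h(t)$, and the corollary follows on inverting the transformation.
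\end{proof}

{\small
\begin{thebibliography}{BGHT}

\bibitem[Al]{Al} L. Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem[AS]{AS} N. Aoki and T. Shioda, \emph{Generators of the N\'eron--Severi group of a Fermat surface}, Arithmetic and geometry I, Progr. Math. 35, Birkh\"auser, 1983.

\bibitem[BGHT]{BGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Bo]{Bo} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, S\'eminaire Bourbaki, Exp. 795, Ast\'erisque 237 (1996).

\bibitem[BD]{BD} C. Breuil and F. Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

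\bibitem[Ca]{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem[Da]{Da} H. Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. 102 (2000).

\bibitem[DM]{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

\bibitem[DR]{DR} B. Dwork and P. Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. 256 (1979).

\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[FS]{FS} N. Freitas and S. Siksek, \emph{Criteria for irreducibility of mod $p$ representations of Frey curves}, J. Th\'eor. Nombres Bordeaux 27 (2015).

\bibitem[GR]{GR} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014).

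\bibitem[Ja]{Ja} A. Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, Algebra Number Theory 8 (2014).

\bibitem[vK]{vK} R. von K\"anel, \emph{The effective Shafarevich conjecture for abelian varieties of $\GL_2$-type}, Forum Math. Sigma 9 (2021).

\bibitem[KK]{KK} R. von K\"anel and A. Kret, \emph{Integral points on coarse Hilbert moduli schemes}, arXiv preprint, July 2023.

\bibitem[Ki1]{Ki1} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Ki2]{Ki2} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Mo]{Mo} F. Momose, \emph{Isogenies of prime degree over number fields}, Compositio Math. 97 (1995).

\bibitem[MB]{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

\bibitem[MP]{MP} M. R. Murty and H. Pasten, \emph{Modular forms and effective Diophantine approximation}, J. Number Theory 133 (2013).

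\bibitem[Pa]{Pa} H. Pasten, \emph{Shimura curves and the $abc$ conjecture}, J. Number Theory 254 (2024).

\bibitem[Pz]{Pz} F. Pazuki, \emph{Theta height and Faltings height}, Bull. Soc. Math. France 140 (2012).

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dotsc,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem[Se]{Se} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, Algebraic number fields, Academic Press, 1977.

\bibitem[Si]{Si} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).

\bibitem[Sn]{Sn} A. Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266.

\bibitem[Ta]{Ta} R. Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu 1 (2002).

\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018); erratum, Ann. of Math. 198 (2023).

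\end{thebibliography}
}

\end{document}
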